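\documentclass[oneside,reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\R{\mathbb R}
\def\p{\partial}
\def\div{\operatorname{div}}
\def\ep{\varepsilon}
\def\av#1{\langle #1\rangle}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cG{\mathcal G}\def\cI{\mathcal I}
\def\cK{\mathcal K}\def\cN{\mathcal N}\def\cR{\mathcal R}\def\cS{\mathcal S}
\def\cT{\mathcal T}\def\cU{\mathcal U}

\begin{document}
\title[Formation of vacuum from smooth data]{Formation of vacuum from smooth data for the compressible Navier--Stokes equations}
\author{Claude}
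\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional compressible Navier--Stokes equations for an ideal gas with constant viscosities, no heat conduction and no external force. For every adiabatic exponent close to one, we construct smooth initial data with uniformly positive density and temperature from which a vacuum forms in finite time. The solution implodes at one point at a time $T$ and continues past $T$, conserving mass, momentum and energy. For $t>T$ the velocity is Lipschitz, the pressure is bounded, and the density is continuous and vanishes at the centre. The result holds in the whole space with a constant far field, and in a ball with the no-slip condition. It rests on an exact self-similar solution in which viscous heating makes the entropy of the central particle infinite.
\end{abstract}
\maketitle

\section{Introduction}
A viscous ideal gas in a domain $\Omega\subseteq\R^3$ obeys the compressible Navier--Stokes equations
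\be\label{ns}
\left\{\begin{aligned}
&\p_t\rho+\div(\rho u)=0,\\
&\p_t(\rho u)+\div(\rho u\otimes u)+\nabla p=\div\mathbb S,\\
&\p_t(\rho E)+\div(\rho Eu+pu)=\div(\mathbb Su)+\kappa\Delta\theta .
\end{aligned}\right.
\ee
The unknowns are the density $\rho$, the velocity $u$ and the pressure $p$. The temperature $\theta$ is a constant multiple of the internal energy $e$, and
\[
E=\tfrac12|u|^2+e,\qquad p=(\gamma-1)\rho e,\qquad
\mathbb S=\mu(\nabla u+\nabla u^t)+\lambda(\div u)\,\mathrm{Id},
\]
with $\gamma>1$. The coefficients are constants, and throughout the paper
\be\label{mul}
\mu>0,\qquad \lambda+\tfrac23\mu>0,\qquad \kappa=0 .
\ee

Vacuum is one of the main obstacles in the theory of \eqref{ns}. Xin \cite{X} showed that a compactly supported density is incompatible with global smoothness, and Xin and Yan localized this result.

\begin{theorem}[\cite{XY}]\label{xy}
Assume \eqref{mul}. Let $V\subset\overline V\subset U\subset\R^3$ be bounded open sets with $U$ connected. If the initial density vanishes on $U\setminus V$ but not identically on $V$, then the Cauchy problem for \eqref{ns} has no global classical solution.
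\end{theorem}

Here the vacuum is put into the data. Whether the flow can \emph{produce} a vacuum from data which contain none is recorded in \cite{XY} as an open problem. In one dimension it cannot; see Kazhikhov and Shelukhin \cite{KS}, Hoff and Smoller \cite{HS}, and Li \cite{Li}. For spherically symmetric flows the question concerns the centre. Xin and Yuan \cite{XYu} exclude the formation of vacuum regions elsewhere, while the weak solutions of Hoff \cite{H} and of Hoff and Jenssen \cite{HJ} leave room for a central vacuum without deciding whether it occurs. For $\kappa>0$, Germain and Iwabuchi \cite{GI} found forward self-similar solutions whose density vanishes at the origin, but their initial velocity and temperature are infinite there.

It is now known that smooth solutions can blow up without any vacuum. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed implosions for the isentropic equations; see also \cite{BCG,CGSS,SWWZ}. Gu and Huang \cite{GH} have treated the full system with $\kappa>0$. In these works dissipation is a vanishing perturbation of an Euler flow, and the solution is followed only up to the singular time. Continuations past an implosion are known for the Euler equations \cite{G,L,CCSV}, and they contain shocks. Backward self-similar solutions which retain the viscosity were studied for $\kappa>0$ by Germain, Iwabuchi and L\'eger \cite{GIL}, who ruled out small ones and looked numerically for large ones.

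We prove that, under \eqref{mul} and for $\gamma$ close to $1$, vacuum does form from smooth, uniformly positive data. The gas first implodes, with inertia, pressure, viscosity and viscous heating all of the same order. The entropy of the central particle becomes infinite. The gas then rebounds and the pressure becomes finite again. Since the entropy cannot decrease, the density at the centre is zero from then on. The last step has a classical inviscid counterpart, the vanishing of the density behind Guderley's reflected shock \cite{G,L}. In our solutions no shock is present at any time.

Section \ref{s2} contains the statements and the main ideas. The self-similar solution is constructed in Section \ref{s3}. The Cauchy problem and the boundary value problem are treated in Section \ref{s4}.

\section{Notations and main theorems}\label{s2}
We write $f\asymp g$ if $C^{-1}g\le f\le Cg$. The domain $\Omega$ is $\R^3$ or a ball centred at the origin.

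\begin{definition}\label{cav}
Let $T$ be an interior point of a time interval $\mathbb I$, and let $\Sigma=\{(0,t):t\ge T\}$. A spherically symmetric triple $(\rho,u,p)$ is a \emph{cavitating solution} on $\Omega\times\mathbb I$, with collapse time $T$ and exponents $\beta\in(\frac34,1)$ and $\omega\in(0,1)$, if the following hold.

(i) On $(\overline\Omega\times\mathbb I)\setminus\Sigma$ it is $C^\infty$, it satisfies \eqref{ns}, and $\rho,p>0$.

(ii) With $\tau=|t-T|+|x|^{1/\beta}$, for $x$ near $0$ and all $t\in\mathbb I$,
\be\label{bounds}
|\nabla u|+\frac{|u|}{|x|}\le\frac C\tau,\qquad p\asymp\frac1\tau,\qquad
\rho\asymp\begin{cases}\tau^{1-2\beta},&t\le T,\\ \tau^{1-2\beta}\big(|x|/\tau^{\beta}\big)^{\omega},&t\ge T.\end{cases}
\ee
\end{definition}

Such a solution is smooth and free of vacuum for $t<T$. At each time $t>T$ its velocity is Lipschitz near the origin, its pressure is bounded there, and
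\[
\rho(x,t)\asymp|x|^\omega\quad\text{as }x\to0 .
\]

\begin{remark}
A cavitating solution satisfies all three conservation laws \eqref{ns} in the sense of distributions on the whole of $\Omega\times\mathbb I$. Indeed, by \eqref{bounds} the conserved densities and their fluxes are $O(|x|^{1-2/\beta})=o(|x|^{-2})$ uniformly in $t$. Hence the error made by cutting a test function off near $x=0$ tends to zero.
\end{remark}

The first theorem provides the model flow.

\begin{theorem}\label{main1}
Assume \eqref{mul}. There is $\gamma_0=\gamma_0(\lambda/\mu)>1$ such that for every $\gamma\in(1,\gamma_0)$ the system \eqref{ns} has a cavitating solution on $\R^3\times\R$, with collapse time $0$ and $\gamma(2\beta-1)<1$, which is self-similar:
\[
(\rho,u,p)(l^\beta x,lt)=(l^{1-2\beta}\rho,\ l^{\beta-1}u,\ l^{-1}p)(x,t),\qquad l>0 .
\]
\end{theorem}

This solution has infinite energy and its density decays at infinity. Our main results show that neither feature plays a role.

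\begin{theorem}\label{main2}
Assume \eqref{mul} and $1<\gamma<\gamma_0$. There are $T>0$ and initial data with
\[
(\rho_0-1,\,u_0,\,p_0-1)\in C_c^\infty(\R^3),\qquad \inf\rho_0>0,\qquad\inf p_0>0,
\]
for which the Cauchy problem for \eqref{ns} has a cavitating solution on $\R^3\times[0,2T)$ with collapse time $T$. It has the exponents of Theorem \ref{main1}, and $(\rho-1,u,p-1)$ is bounded in $L^2(\R^3)$ on $[0,2T)$.
\end{theorem}

\begin{theorem}\label{main3}
Assume \eqref{mul} and $1<\gamma<\gamma_0$, and let $\Omega$ be a ball. There are $T>0$ and data $(\rho_0,u_0,p_0)\in C^\infty(\overline\Omega)$, with $\rho_0,p_0>0$ on $\overline\Omega$ and equal to a constant state at rest near $\p\Omega$, for which \eqref{ns} with $u|_{\p\Omega}=0$ has a cavitating solution on $\Omega\times[0,2T)$. Its collapse time is $T$, and it has the exponents of Theorem \ref{main1}.
\end{theorem}

The vacuum does not depend on our way of continuing the solution.

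\begin{corollary}\label{cor}
For the classical solutions on $[0,T)$ in Theorems \ref{main2} and \ref{main3}, the entropy $\log(p/\rho^\gamma)$ at the origin tends to $+\infty$ as $t\uparrow T$. Consider any spherically symmetric continuation in which the entropy of each particle does not decrease. Whenever its pressure is bounded at a time $t>T$, its density at that time tends to zero as the enclosed mass tends to zero.
\end{corollary}

\begin{remark}
The vacuum set is a single point, and it appears only after the classical solution has broken down. We do not decide whether the density can tend to zero at the first singular time, or whether a ball of vacuum can open. We do not compute $\gamma_0$, and we claim neither stability of the data nor uniqueness of the continuation.
\end{remark}

Let us describe the proofs. The system has a two-parameter scaling group, so the exponent $\beta$ is free. We use it as a shooting parameter in a Wa\.zewski argument \cite{Ha}. The first observation is that the orbits along which $u\cdot x/|x|^2$ is negative and increasing in $|x|$ form a region with just two exits, both transversal, and that an orbit which never leaves it has the right behaviour at infinity. As $\gamma\to1$ both exits are used in the range $1-\beta\asymp(\gamma-1)^{1/3}$. For $t>0$ we shoot inward from infinity. The second observation is a Morawetz type identity, \eqref{X} below, which separates the orbits having a sink at the origin from the others and yields a bound for the pressure.

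To localize, we linearize in Lagrangian coordinates for both signs of time at once, using the effective viscous flux \cite{H2} as an unknown. The linearized operator commutes with dilations. We invert it in a generic power weight, following the method of Kondrat'ev \cite{K} for conical points. The initial data are an output of this inversion, so no information on unstable modes is needed.

\section{Proof of Theorem \ref{main1}}\label{s3}
After dividing $\rho,p,\mu,\lambda$ by $2\mu+\lambda$ we have $2\mu+\lambda=1$. Put
\[
\delta=\gamma-1,\qquad \zeta=\lambda+\tfrac23\mu\in(0,1).
\]
We always assume $\delta\le\frac14$ and $\frac34<\beta<1$. For a radial field $u=wx$ set
\be\label{DLF}
D=\div u,\qquad L=D-3w,\qquad F=D-p,\qquad Q=\zeta D^2+(1-\zeta)L^2 .
\ee
With $\frac d{dt}=\p_t+u\cdot\nabla$, the system \eqref{ns} reads
\be\label{rad}
\frac{d\rho}{dt}=-\rho D,\qquad \rho\frac{du}{dt}=\nabla F,\qquad \frac{dp}{dt}=-\gamma pD+\delta Q .
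\ee
For each value of $\iota=\operatorname{sign}t$ we look for a solution of the form
\be\label{ans}
\rho=|t|^{1-2\beta}R(y),\qquad u=\frac{w(y)}{|t|}\,x,\qquad p=\frac{P(y)}{|t|},\qquad y=\frac{|x|}{|t|^\beta}.
\ee
In this section $w,D,L,F,Q$ denote the profiles. Thus $D=F+P$ and $L=F+P-3w=yw'(y)$. Put $v=\beta-\iota w$ and $J=Rvy^2$, and use the variable $s$ defined by $\dot y=dy/ds=-\iota vy$. The material derivative of a function $g(y)$ is then $\dot g/|t|$, and \eqref{rad} becomes
\be\label{ode}
\begin{aligned}
\dot v&=vL,&\qquad \dot J&=-(\iota+w)J,\\
\dot F&=J\big(vL+w(1-\iota w)\big),&\qquad \dot P&=(\iota-\gamma D)P+\delta Q .
\end{aligned}
\ee
Conversely, an orbit with $v,J,P>0$ gives a solution of \eqref{rad}. We shall also use
\be\label{G}
G=F+\iota Jw,\qquad \dot G=-2\iota Jw^2 .
\ee
Positivity of $v,J,P$ is preserved as $s$ increases. Since $\gamma-\delta=1$,
\be\label{ric}
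\dot P\le-P^2+C(1+P)\quad\text{as long as $F$ and $w$ are bounded.}
\ee
By \eqref{ode}--\eqref{ric}, an orbit can be continued as long as $w$ stays bounded.

\subsection{The collapse}
Here $\iota=-1$, so $v=\beta+w$, $G=F-Jw$, and $y$ increases with $s$. Let
\[
\cU=\{v,J,P,G>0,\ \ w<0,\ \ L>0\}.
\]

\begin{lemma}\label{block}
Let $\beta<2/(3\gamma-1)$. An orbit can leave $\cU$ only transversally, and only through one of the disjoint faces $\{w=0,\,L>0\}$ and $\{L=0,\,w<0\}$. If it never leaves $\cU$, there are $\rho_*,u_*,p_*>0$ such that, as $y\to\infty$,
\be\label{far}
R\sim\rho_*y^{1/\beta-2},\quad w\sim-u_*y^{-1/\beta},\quad P\sim p_*y^{-1/\beta},\quad F=O(y^{-1/\beta}).
\ee
\end{lemma}
\begin{proof}
The function $G$ increases. If $w=0$, then $L=G+P>0$, so $\dot w>0$. Next, \eqref{ode} gives $\dot L=N+LN_1$, where $N_1$ is a polynomial in the unknowns and
\[
N=Jw(1+w)-(1+3\gamma w)P+9\delta\zeta w^2 .
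\]
At an exit with $L=0$ and $w<0$ we have $N\le0$. If $N=0$, then $\dot w=0$ and $\dot P=-Jw(1+w)$, so
\[
\ddot L=\dot N=Jw(1+w)\big(2+(3\gamma-1)w\big)<0 .
\]
This would make $L$ negative just before the exit. Hence $\dot L<0$.

Suppose that the orbit stays in $\cU$. Then $w$ increases to some $w_\infty\in(-\beta,0]$, and $\int^\infty L\,ds<\infty$. Where $F<0$ we have $L\le P+3|w|$. Since $Q\le L^2+9w^2$ in $\cU$, it follows that there
\be\label{Pup}
\dot P\le-(1+3\gamma w)P+3\delta|w|(L+3|w|).
\ee

Assume $w_\infty<0$. Then $\log J\sim(1-w_\infty)s$. By l'H\^opital's rule $G/J\to2w_\infty^2/(1-w_\infty)$, so $F/J\to w_\infty(1+w_\infty)/(1-w_\infty)<0$. Hence $P\ge3w-F\ge cJ$ for large $s$. On the other hand \eqref{Pup} gives $\log P\le(-1-3\gamma w_\infty+o(1))s$. Together these imply $2+(3\gamma-1)w_\infty\le0$, which is false. So $w_\infty=0$.

For large $s$ we now have $\dot F=Jv(F+P)+Jw(1+w-3v)>JvF$. If $F\ge0$ at such an $s$, then $L\ge F\ge c>0$ later on, which contradicts $\int L<\infty$. So $F<0$, and $|F|,L\le P+3|w|$. By \eqref{Pup},
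\[
\dot P\le-(1-C|w|)P+Cw^2 ,
\]
and therefore $P,F\to0$. From $\dot G=2|w|(G-F)$ we get $G=e^{o(s)}$. As $J\ge ce^s$, the function $|w|=(G-F)/J$ is integrable. Thus $G$, $Je^{-s}$, $|w|e^s$ and $ye^{-\beta s}$ have positive limits, and $P,F,L=O(e^{-s})$. Finally $Pe^s$ has a positive limit, because $D$ and $Qe^s$ are integrable and $Q\ge0$. This is \eqref{far}.
\end{proof}

We turn to the orbits which are regular at $y=0$. Let
\be\label{par}
\beta=1-b,\qquad b=\alpha\delta^{1/3},\qquad D_0=1-2\beta,\qquad P_0=\frac{\delta\zeta D_0^2}{1+\gamma D_0},
\ee
where $\alpha$ lies in a compact subset of $(0,\infty)$. For small $\delta$ we have $\beta<2/(3\gamma-1)$ and $1+\gamma D_0=2\gamma b-\delta>0$. The latter says that $\gamma(2\beta-1)<1$. Moreover $P_0/b^2\to\zeta/(2\alpha^3)$ and $\delta/P_0\to0$ as $\delta\to0$.

\begin{lemma}\label{origin}
For small $\delta$ there is an orbit, depending continuously on $\alpha$, for which $R,w,P$ are analytic functions of $y^2$ near $y=0$, with $R(0)>0$ and $P(0)=P_0$. As $\delta\to0$, $(v,J,F,P/P_0)$ converges on every half-line $s\le s_0$, uniformly in $\alpha$, to a limit which does not depend on $\alpha$. Along this limit, as $s\to\infty$,
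\[
v\to0,\qquad Jv\to0,\qquad F\to-1-P_1\quad\text{for some }P_1>4 .
\]
\end{lemma}
\begin{proof}
Use $\Pi=P/P_0$ as an unknown, so that $\dot\Pi=-(1+\gamma D)\Pi+(\delta/P_0)Q$. The point $J=0$, $F=D_0-P_0$, $\Pi=1$, $v=v_0=(1+\beta)/3$ is an equilibrium. In this order of the variables the linearization is triangular, with eigenvalues $2v_0,\,0,\,-\sigma_0,\,-3v_0$, where
\be\label{sig}
\sigma_0=1+\gamma D_0+\gamma P_0-2\delta\zeta D_0>0 .
\ee
Only one eigenvalue is positive, so there are no resonances. The branch of the unstable manifold with $J\sim e^{2v_0s}$ is therefore a convergent power series in $e^{2v_0s}$. It depends continuously on $(b,\delta,P_0,\delta/P_0)$, up to and including the value $(0,0,0,0)$. Both $y^2$ and $J$ are $e^{2v_0s}$ times a nonvanishing series. This gives the assertions at $y=0$.

In the limit, $w=v-1$, $L=F-3w$ and $\dot\Pi=-(1+F)\Pi$. With $I=Jv$,
\[
\dot L=(I-3v)L+Iw,\qquad \dot F=I(L+w)=I(F-2w),\qquad \dot I=(5+F-4v)I .
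\]
At $s=-\infty$ we have $L=0$ and $w=-\frac13$. The first equation then gives $L<0$ and $-1<w<-\frac13$ for all $s$. So the orbit is global and $\dot F\le-I/3$. Suppose $F\ge-5$ for all $s$. Then $I$ is integrable at $+\infty$, and so is $v=I/J$. But then $\dot I\ge-4vI$ keeps $I$ away from zero, a contradiction. Hence $F$ falls below $-5$. It follows that $I$ and $v$ decay exponentially and that $F$ has a finite limit less than $-5$.
\end{proof}

For $\delta>0$ the small pressure eventually matters. To follow it, put
\[
I=Jv,\qquad B=bJ,\qquad A=\frac B{\sqrt{IP}},\qquad\text{so that}\qquad v=\frac{bI}B=\frac bA\sqrt{\frac IP}.
\]
By \eqref{ode},
\be\label{IBA}
\begin{aligned}
\dot I&=(1-w+L)I,&\qquad \dot B&=(1-w)B,\\
\dot F&=IL+w(I+B),&\qquad \tfrac d{ds}\log A^2&=2(b+v)+\delta(D-Q/P).
\end{aligned}
\ee
Fix $\eta>0$, small in terms of $P_1$. Choose $s_0$ so that $v$, $I$ and $|F+1+P_1|$ are less than $\eta^2$ at $s_0$ on the limit orbit. By Lemma \ref{origin}, $A(s_0)^2=(b^2/P_0)J/(v\Pi)$ tends to a positive multiple of $\alpha^3$ as $\delta\to0$. Choose $\alpha_-<\alpha_+$ so that the limits of $A(s_0)$ are $\eta^2$ and $10$ respectively. In the next two proofs $C$ depends only on $P_1$, while $C'$ and $c'$ may depend on $\eta,s_0,\zeta$ but not on $\delta$.

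\begin{lemma}\label{enter}
For small $\delta$ and $\alpha\in[\alpha_-,\alpha_+]$ there is a time $s_1$, continuous in $\alpha$, at which $B=\eta^3$, the orbit lies in $\cU$, and
\[
L>\tfrac32,\qquad |F+1+P_1|+I+v+\Big|\log\frac A{A(s_0)}\Big|\le C\eta^2,\qquad v\ge c'b .
\]
If $\alpha=\alpha_-$, then $v(s_1)\ge4b$.
\end{lemma}
\begin{proof}
Let $[s_0,s']$ be the maximal interval on which
\[
B\le\eta^3,\qquad |F+1+P_1|\le\eta,\qquad v\le\eta,\qquad \tfrac12\le A/A(s_0)\le2 .
\]
On it $1\le\dot B/B\le2$, so $s'-s_0\le C'|\log b|$. By \eqref{ric}, $P+|L|+Q\le C$. Also $\frac d{ds}P^{-1}\le-(P_1-\eta)P^{-1}+\gamma$, so
\be\label{Plow}
\frac1P\le\frac\gamma{P_1-\eta}+\frac{e^{-(P_1-\eta)(s-s_0)}}{P(s_0)},\qquad P(s_0)\ge c'b^2 .
\ee
Insert this into $I=B^2/(A^2P)$ and $v=bB/(A^2P)$. In the first term use $B\le\eta^3e^{s-s'}$ and $A\ge\eta^2/4$, and in the second use $B\le B(s_0)e^{2(s-s_0)}$. The result is
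\[
I\le C\eta^2\big(e^{2(s-s')}+e^{-(P_1-4-\eta)(s-s_0)}\big),\qquad v\le C'be^{s-s'}+4\eta^2e^{-(s-s_0)} .
\]
Since $P_1>4$, the suprema and the integrals of $I,v,B$ are at most $C\eta^2$ for small $\delta$. Now \eqref{IBA} gives $|F+1+P_1|\le C\eta^2$ and
\[
|\log(A/A(s_0))|\le C\eta^2+C'(b+\delta/b^2)|\log b| .
\]
The last term tends to zero with $\delta$. So the interval ends because $B=\eta^3$. We set $s_1=s'$, which is continuous in $\alpha$ because $\dot B>0$.

We have $e^{2(s_1-s_0)}\ge c'/b$. At $s_1$ the last term of \eqref{Plow} is therefore at most $C'b^{(P_1-\eta)/2-2}$, which tends to zero. Hence $P(s_1)\ge P_1-2\eta$ and $L(s_1)\ge2-C\eta$. Since $J(s_1)=\eta^3/b$ is large, $G=F-Jw>0$. Finally $v(s_1)=b\eta^3/(A^2P)$. This is at least $c'b$, and it is at least $b/(C\eta)$ when $\alpha=\alpha_-$.
\end{proof}

\begin{lemma}\label{ends}
For small $\delta$, the orbit leaves $\cU$ through $\{L=0\}$ if $\alpha=\alpha_+$, and through $\{w=0\}$ if $\alpha=\alpha_-$.
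\end{lemma}
\begin{proof}
The quantity $F+3-I+B/3$ is at most $-2$ at $s_1$. Its derivative is $(2w-1)I+(1+2w)B/3$. Since $L\le F+P+3$, we obtain
\be\label{IP}
L+2+\tfrac13B\le I+P\qquad\text{for $s\ge s_1$, as long as }w\le-\tfrac12 .
\ee

Let $\alpha=\alpha_+$. At $s_1$ we have $I<P$ and $A\ge9$. As long as $L>0$, $I\le P$ and $A\ge7$, we have $v\le b$, and \eqref{IP} gives $P\ge1$ and $L\le2P$. Then $Q/P\le2L+9$ and
\[
\tfrac d{ds}\log A^2\ge2b-12\delta-2\delta L\ge-2\delta L,\qquad \int_{s_1}^sL\le\log\frac b{v(s_1)}\le C' .
\]
So $A\ge8$. Moreover $I=P$ cannot occur, since \eqref{IP} would give $L\le B(2/A-1/3)<0$. Thus $v\le b$ as long as the orbit is in $\cU$, and $w$ can neither reach $0$ nor tend to $0$. By Lemma \ref{block} the orbit leaves through $\{L=0\}$.

Let $\alpha=\alpha_-$. In $\cU$ we have $v\ge4b$, that is, $B\le I/4$. Hence
\be\label{Fup}
\dot F\ge I(L-\tfrac54).
\ee
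Suppose that $L=\frac32$ while $v\le\frac1{20}$. Then $D\le-\frac54$ and $\dot P\ge P/4$, so by \eqref{IP}
\[
\dot L\ge\tfrac14(I+P)-3vL\ge\tfrac78-\tfrac9{40}>0 .
\]
Thus $L\ge\frac32$ until $v$ reaches $\frac1{20}$, which it does in finite time. Up to that time \eqref{Fup} gives $\dot F\ge I(L+2)/14\ge\dot I/14$. At that time $I\ge\eta^3/(20b)$, and so $F>2$. From then on $L\ge F$, and $F$ increases by \eqref{Fup}, as long as $w<0$. So $L>2$ until $w=0$.
\end{proof}

By Lemmas \ref{block}, \ref{enter} and \ref{ends}, the two exits correspond to disjoint, nonempty, relatively open subsets of $[\alpha_-,\alpha_+]$. Some $\alpha$ belongs to neither. \emph{We fix this $\alpha$, and with it $\beta$.} The orbit gives a smooth solution \eqref{ans} on $\R^3\times(-\infty,0)$ with $\rho,p>0$ which satisfies \eqref{far}.

\subsection{The rebound}
Now $\iota=1$, so $v=\beta-w$, $G=F+Jw$, $\dot w=-vL$, and $y$ decreases with $s$. We need an orbit which satisfies \eqref{far} as $s\to-\infty$, with the same $\rho_*,u_*,p_*$.

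\begin{lemma}\label{family}
Let $K$ be large and let $z_0=e^{s_0}$ be small in terms of $K$. There is a continuous family of orbits on $(-\infty,s_0]$, indexed by $q\in[0,K]$, which satisfy \eqref{far} and $F(s_0)=-qz_0$. On $(-\infty,s_0]$ we have $-w\asymp e^s$, $P\asymp e^s$, $J\asymp e^{-s}$ and $-G\asymp1$, with constants independent of $K$.
\end{lemma}
\begin{proof}
Let $z=e^s$, $\hat J=zJ$, $\hat Q=Q/z^2$, and $\hat g=g/z$ for $g=w,P,F,D$. Then $\hat w=(G-z\hat F)/\hat J$. With $k=\beta^2\rho_*$, the system becomes
\[
\hat J_z=-\hat w\hat J,\qquad G_z=-2\hat J\hat w^2,\qquad \hat P_z=-\gamma\hat D\hat P+\delta\hat Q,\qquad z^2F_z-kF=zH,
\]
where $H=(\hat Jv-k)\hat F+\hat J\big(v(\hat P-3\hat w)+\hat w(1-w)\big)$. We integrate the equations for $Y=(\hat J,G,\hat P)$ from $Y(0)=(\beta\rho_*,-\beta\rho_*u_*,p_*)$, and we write the last equation as
\[
F(z)=-qz_0e^{k/z_0-k/z}-\int_z^{z_0}e^{k/z'-k/z}H(z')\frac{dz'}{z'} .
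\]
If $z_0\le k/2$, then $(ze^{k/z})_z\le-ke^{k/z}/(2z)$, so the right side is bounded by $z(q+2k^{-1}\sup|H|)$. Consider the continuous functions on $(0,z_0]$ with $|Y-Y(0)|\le\sqrt{z_0}$ and $|\hat F|\le2K$. For these, $|H|\le C$ with $C$ independent of $K$, once $z_0$ is small. So the integral equations map this set to itself. In the norm $z_0^{-1/2}\sup|Y|+\sup|\hat F|$ their Lipschitz constant is at most $C_K\sqrt{z_0}$. The fixed point, with $y$ normalized by $yz^\beta\to1$, has the stated properties.
\end{proof}

Along these orbits $G$ is negative and decreasing. Define
\be\label{X}
X=y^2(2w-G),\qquad\text{so that}\qquad \dot X=2y^2\big(vw-vP+\beta Jw\big)
\ee
by \eqref{ode} and \eqref{G}.

\begin{lemma}\label{shoot}
For suitable $K$ and $z_0$ there is $q\in[0,K]$ such that $w\le\frac12$ and $X\ge0$ on the maximal interval of existence.
\end{lemma}
\begin{proof}
Let $S_+$ be the set of $q$ for which $w>\frac12$ at some time, and $S_-$ the set for which $X<0$ at some time. Both are open. If $X<0$, then $w<0$ and $\dot X<0$, so these inequalities persist. If $w\ge\frac12$ and $L=0$, then $P=3w-G+Jw>(3+J)w$, and
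\[
\dot L=Jw(1-w)+(1-3\gamma w)P+9\delta\zeta w^2<Jw\big(2-(3\gamma+1)w\big)+3w(1-3w)<0 .
\]
So $w$ has no local maximum above $\frac12$, and $w>\frac12$ persists as well. Hence $S_+\cap S_-=\emptyset$. By connectedness it suffices to show that $0\notin S_+$ and $K\in S_+$. We use
\be\label{Ffw}
\dot F=J\big(v(F+P)+w(1+2w-3\beta)\big),
\ee
where $1+2w-3\beta<0$ for $w\le\frac12$.

If $F\ge0$ and $w<0$, then $\dot F>0$ and $\dot w<0$. So for $q=0$ we have $w<0$ at all times, and $0\notin S_+$.

For $q=K$ we use the energy balance. The quantity
\[
\Xi=\frac{vP}\delta+\frac{Jw^2}2+wF-3(1-\zeta)w^2
\]
satisfies
\[
\dot\Xi=3v\Xi-(3\beta-1)\Big(\frac{vP}\delta+\frac{Jw^2}2\Big)\le3v\Xi .
\]
Let $[s_0,s']\subset[s_0,s_0+1]$ be the maximal interval on which $F\le-Kz_0$ and $w(s_0)\le w\le\frac12$. On it, with constants independent of $K$, we have $\frac14\le v\le2$, $\Xi\le Cz_0$, $J\asymp1/z_0$, and $|F|=|G-Jw|\le C/z_0$. As $J\ge6$ and $\delta w/v\le\frac12$, the bound for $\Xi$ gives $P\le Cz_0+|F|/2$. If $K$ is large, then
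\[
L\le Cz_0-\tfrac12|F|<0,\qquad \dot F\le J\big(Cz_0-\tfrac18|F|\big)\le-\tfrac1{16}J|F| .
\]
So $w$ increases and $|F|\ge Kz_0e^{c(s-s_0)/z_0}$. For small $z_0$ this forces $s'<s_0+1$. Then $w(s')=\frac12$ and $\dot w(s')>0$, so $K\in S_+$.
\end{proof}

\begin{lemma}[Key estimates]\label{key}
The orbit of Lemma \ref{shoot} is global, and $y\to0$ as $s\to\infty$. There are $D_+\in(1/\gamma,1)$ and $P_+>0$ such that $(J,w,D,P)\to(0,D_+/3,D_+,P_+)$ exponentially. Moreover
\be\label{vac}
R\sim R_+y^\omega\ \text{ with }R_+>0,\qquad \omega=\frac{D_+-2\beta+1}{\beta-D_+/3}\in(0,5b),
\ee
and
\be\label{sigp}
\gamma D_++\gamma P_+-2\delta\zeta D_+>1 .
\ee
\end{lemma}
\begin{proof}
We work on $s\ge s_0$, where $y$ decreases from $y_0$ to some $y_*\ge0$. Put $U=yw$ and $M=Jy$. Then $\dot M=-(1+\beta)M$ and $dM/dy=(1+\beta)Ry^2$.

\emph{Step 1: integral bounds.} The terms $vw$ and $\beta Jw$ in \eqref{X} contribute at most $y^2v+y_0M$ to $\dot X$, and this is integrable in $s$. Since $X\ge0$, it follows that $X$ is bounded and that $y^2v(P+|w|)$ is integrable in $s$. Also
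\[
\frac d{ds}\log\frac P{R^\gamma}=1-\gamma(2\beta-1)+\frac{\delta Q}P>0,
\]
so $R\le C(1+P)$. Consequently
\be\label{mor}
\int_{y_*}^{y_0}\big(|U|+yP+yR\big)\,dy<\infty .
\ee

\emph{Step 2: no mass collects at the origin.} We claim that
\be\label{Jv}
\int Jv\,ds=\int_{y_*}^{y_0}\frac M{y^2}\,dy<\infty .
\ee
This is clear if $y_*>0$. If $y_*=0$ and $M\to0$, it follows from \eqref{mor} and $M=(1+\beta)\int_0^yRy^2$. Suppose that $y_*=0$ and $M\ge M_*>0$. We have
\[
\frac{dU}{dy}=w+L=P-\frac{MU+X}{y^2}.
\]
If $M_*U<-2\sup X$ at some point, then $dU/dy\ge M_*|U|/(2y^2)$ for all smaller $y$. So $|U|\ge ce^{M_*/(2y)}$, contrary to \eqref{mor}. Hence $U$ is bounded. But then $R=M/(y^2(\beta y-U))\ge c/y^2$, which again contradicts \eqref{mor}.

\emph{Step 3: pointwise bounds.} The inequality $X\ge0$ means $w\ge G/2$. Also $w\le\frac12$, $v\ge\frac14$ and $v\ge-w$. Hence $w^2\le v(1+|G|)$. By \eqref{G}, \eqref{Jv} and Gronwall's inequality, $G$ is bounded, and so is $w$. Thus the orbit is global, $y\to0$ and $J\to0$, and $F$ tends to $F_+=\lim G<0$. By \eqref{ric}, $P$ is bounded. For large $s$ we have $\dot P\ge P(1-\gamma P)$, so $\liminf P>0$.

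\emph{Step 4: convergence.} We can write
\[
\dot P=-\varphi(D)+\delta(1-\zeta)L^2+o(1),\qquad \varphi(D)=(D-F_+)(\gamma D-1)-\delta\zeta D^2 .
\]
The convex quadratic $\varphi$ is negative on $[F_+,1/\gamma]$ and positive at $1$. Let $D_+\in(1/\gamma,1)$ be its larger root. Then $\varphi'(D_+)>0$, which is \eqref{sigp} with $P_+=D_+-F_+$.

Let $D_1\le D_2$ be the lower and upper limits of $D$. Since $(y^3w)'=y^2D$ and $w$ is bounded, $3w$ is the mean of $D$ over the ball of radius $y$. So $\limsup|L|\le D_2-D_1$. Evaluate the equation along sequences on which $\dot P\to0$ and $P$ tends to its lower or upper limit. This gives
\[
\varphi(D_1)\ge0,\qquad\varphi(D_2)\le\delta(1-\zeta)(D_2-D_1)^2 .
\]
As $D_1>F_+$, the first inequality implies $D_1\ge D_+$. Therefore $\varphi(D_2)\ge(\gamma-\delta\zeta)(D_2-D_1)^2$. Since $\gamma>\delta$, we conclude that $D_1=D_2=D_+$ and $L\to0$.

Now $J$ and $F-F_+$ are $O(e^{-s})$. Up to terms of this size, $(P,w)$ solves a planar autonomous system, and it converges to an equilibrium with eigenvalues $-\varphi'(D_+)$ and $3\beta-D_+$. Both are nonzero, so the convergence is exponential. Finally, \eqref{vac} follows from $\dot R=(2\beta-1-D)R$, $\dot y=-vy$ and $2\beta-1<1/\gamma<D_+<1$.
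\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Use the two profiles in \eqref{ans}. By \eqref{far}, for $x\ne0$ both halves converge locally uniformly, as $t\to0$, to
\[
\rho=\rho_*|x|^{1/\beta-2},\qquad u=-u_*|x|^{-1/\beta}x,\qquad p=p_*|x|^{-1/\beta}.
\]
The bounds \eqref{bounds} follow from \eqref{far} and Lemmas \ref{origin} and \ref{key}. It remains to prove smoothness across $t=0$ for $x\ne0$.

Let $z=e^{-|s|}\asymp y^{-1/\beta}$ as $y\to\infty$. We claim that all $s$-derivatives of $w,P,F$ and $\epsilon=1/(Jv)$ are $O(z)$. The equation for $F$ is
\[
\epsilon\dot F=F+H_1,\qquad H_1=P+w(1-\iota w-3v)/v .
\]
Suppose that $F^{(j)}=O(z)$ for $j<k$. By \eqref{ode}, the derivatives of $w,P,H_1,\epsilon$ up to order $k$ are $O(z)$, and $F^{(k)}=O(1)$. Differentiating $k$ times, we find that $Z=F^{(k)}/z$ satisfies
\[
\epsilon\dot Z=(1+O(z))Z+O(1).
\]
For $\iota=1$ we have $s\to-\infty$, and this equation keeps $Z$ bounded. For $\iota=-1$, a large value of $|Z|$ would make it grow like $\exp(ce^s)$, whereas $Z=O(e^s)$. This proves the claim by induction.

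So all space derivatives of $(\rho,u,p)$ are bounded near each point $(x,0)$ with $x\neq0$. By interpolation they are continuous across $t=0$, and \eqref{rad} gives the time derivatives.
\end{proof}

\section{Proof of Theorems \ref{main2}, \ref{main3} and Corollary \ref{cor}}\label{s4}
We keep the collapse at $t=0$ and work on $[-T,T)$. We use the standard $L^6$ and Schauder theories for linear parabolic equations \cite{Kr,Lb}. In particular, in at most three space dimensions a function in $W^{2,1}_6$ and its spatial gradient are H\"older continuous.

\subsection{Lagrangian coordinates}
From now on $w,D,L,F,Q$ are the physical quantities \eqref{DLF}. Let $m=\int_0^r\rho r^2dr$ and $V=1/\rho$, and put
\[
r^3=3\int_0^mV\,dm,\qquad \av g=\frac3{r^3}\int_0^mgV\,dm,\qquad \Delta_Vg=\frac{(r^4g_m)_m}V=4rg_m+\frac{r^4}Vg_{mm}.
\]
Then $D=F+p$, $w=\av D/3$ and $L=D-\av D$. The momentum equation is $r_{tt}=r^2F_m$. Taking its divergence, we get
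\be\label{lag}
\begin{gathered}
(\log V)_t=F+p,\qquad p_t=W:=-\gamma pD+\delta Q,\\
F_t=\Delta_VF-W-\tfrac13(D^2+2L^2).
\end{gathered}
\ee
Conversely, \eqref{lag} implies $(r^2r_{tt}-r^4F_m)_m=0$, because $r^2r_t=\int_0^mDV$ and $(2rr_t^2)_m=\frac23V(D^2-L^2)$. So \eqref{lag} gives back \eqref{rad} whenever $r^4F_m\to0$ as $m\to0$. This will hold in the spaces used below.

The solution of Theorem \ref{main1} is smooth on the half-plane $\{t\in\R,\ m>0\}$. It is homogeneous under the dilations $(t,m)\mapsto(lt,l^{1+\beta}m)$. Until \S\ref{s43} all coefficients and averages refer to this solution. Put
\[
a=m^{1/(1+\beta)},\qquad\tau=|t|+a\asymp|t|+r^{1/\beta}.
\]
On each side of $t=0$, $a/|t|$ is a constant multiple of $e^{-\iota s}$. By Lemmas \ref{origin} and \ref{key}, for some $c>0$,
\be\label{bg}
p\asymp\tau^{-1},\quad |D|\le C\tau^{-1},\quad |L|\le C\tau^{-1}(a/\tau)^c,\quad |rF_m|+\Big|\frac{r^4}VF_{mm}\Big|\le C\tau^{-2}.
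\ee
For the last bound we used $rF_m=w_t+w^2$ and $\Delta_VF=D_t+\frac13(D^2+2L^2)$.

Near the axis $m=0$ we regard functions of $m$ as radial functions of $\xi\in\R^3$, where $|\xi|=\sigma=m^k$. Then
\be\label{chart}
\Delta_V=\mathsf a\Big(\p_\sigma^2+\frac{\mathsf n}\sigma\p_\sigma\Big),\qquad
\mathsf a=\frac{k^2r^4\sigma^2}{Vm^2},\qquad \mathsf n=1+\frac1k\Big(\frac{4mV}{r^3}-1\Big).
\ee
For $t<0$ we take $k=\frac13$. The solution is then smooth in $(t,\xi)$, and $\mathsf n=2$ and $L=0$ at $\xi=0$. For $t>0$ we have $V\sim c(t)m^{-\vartheta}$ with $\vartheta=\omega/(3+\omega)$, and we take $k=(2+\vartheta)/6$. Then $\mathsf a$ and $\mathsf n$ are continuous up to $\xi=0$, where $\mathsf a>0$ and $\mathsf n=2+O(\omega)$. On radial functions \eqref{chart} coincides with $\mathsf a_{ij}\p_{ij}$, where
\[
\mathsf a_{ij}=\mathsf a\Big(\frac{\xi_i\xi_j}{\sigma^2}+\frac{\mathsf n}2\Big(\delta_{ij}-\frac{\xi_i\xi_j}{\sigma^2}\Big)\Big).
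\]
Since $\omega\to0$ as $\gamma\to1$, we may decrease $\gamma_0$ so that, near the axis, this matrix is close enough to a multiple of the identity for the $W^{2,1}_6$ theory to hold by perturbation.

We use three scales of spaces. The norms of $X_\nu$ and $Y_\nu$ are
\[
\sup_{l>0}\,l^{-\nu}\|g(lt,l^{1+\beta}m)\|,
\]
where $\|\cdot\|$ is the norm of $W^{2,1}_6$ and of $L^6$, respectively, on $\{1<\tau<2\}$. It is computed in $(t,\xi)$ near the axis and in $(t,m)$ elsewhere. The space $Z_\nu$ consists of the Borel functions with
\[
|g|\le C\tau^\nu,\qquad |g(t,m)-g(t,0)|\le C|t|^\nu(a/|t|)^{1/2}\quad\text{for }t<0,\ a\le|t|,
\]
normed by the best $C$. We have $X_\nu\subset Z_\nu$ because $(1+\beta)/3>\frac12$, and $Z_\nu Z_{\nu'}\subset Z_{\nu+\nu'}$. For $|\nu|\le1$ the average $\av\cdot$ is bounded on $Z_\nu$ and on $\tau^\nu L^\infty$.

\subsection{The linearized system}
Let $h=(\ell,\pi,f)$ be a perturbation of $(\log V,p,F)$. The linearization of \eqref{lag}, with sources, is
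\be\label{lin}
\ell_t=\pi+f,\qquad \pi_t=c_0\pi+c_1f+\cA h+g_1,\qquad f_t=\Delta_Vf+\cB h+g_2,
\ee
where
\[
\begin{gathered}
c_1=-\gamma p+2\delta\big(\zeta D+(1-\zeta)L\big),\qquad c_0=c_1-\gamma D,\\
\cA h=-2\delta(1-\zeta)L\big(\av{\pi+f+D\ell}-\av D\av\ell\big).
\end{gathered}
\]
The term $\cB h$ is a linear combination of $\ell,\pi,f$, their averages, and $\av{D\ell}$. Its coefficients are homogeneous, and they are smooth in $(t,\xi)$ for $t<0$. Let $B_\ep$ be the space of $h$ with $|\ell|+\tau|\pi|+\tau|f|\le C\tau^\ep$. By \eqref{bg}, $\cB$ maps $B_\ep$ into $\tau^{\ep-2}L^\infty\subset Y_{\ep-2}$. Since $L=O(|\xi|^2)$ for $t<0$, $\cA$ maps $B_\ep$ into $Z_{\ep-2}$. Put $\ep_0=\min(\frac12,\sigma_0)$, with $\sigma_0$ as in \eqref{sig}.

\begin{lemma}\label{inv}
Let $K$ be large. For $0<\ep<\ep_0$, the operators $\p_t-\Delta_V+K/\tau$, $\p_t-c_0$ and $\p_t$ have bounded right inverses
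\[
\cG:Y_{\ep-2}\to X_{\ep-1},\qquad\cT:Z_{\ep-2}\to Z_{\ep-1},\qquad\cI:Z_{\ep-1}\to Z_\ep .
\]
They do not depend on $\ep$ and are homogeneous under dilations.
\end{lemma}
\begin{proof}
Cover the half-plane by the dyadic dilates of finitely many small patches. On each rescaled patch the first operator is a small perturbation of one with constant coefficients. So it has a local inverse satisfying
\[
\|f\|_{W^{2,1}_6}+K^{1/2}\|\nabla f\|_{L^6}+K\|f\|_{L^6}\le C\|g\|_{L^6}.
\]
Glue these inverses with a partition of unity. The commutators are of first order, so we get left and right inverses up to errors of norm $O(K^{-1/2})$, uniformly for $0\le\ep\le1$. A Neumann series gives a two-sided inverse $\cG$. It is homogeneous by uniqueness.

Let $\Phi=\exp\int_{t'}^tc_0(t'',m)\,dt''$ and $\tau'=|t'|+a$. Up to $O((a/\tau)^c)$, the function $\tau c_0$ equals $1-\sigma_0$ for $t<0$, and it equals a constant less than $-1$ for $t>0$, by \eqref{sigp}. Hence
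\[
\Phi\le C(\tau/\tau')^{\sigma_0-1}\quad(t'\le t\le0),\qquad\Phi\le C\tau'/\tau\quad(0\le t'\le t).
\]
For $t<0$ and $a\le|t|$ we also have $\Phi/\Phi|_{m=0}=1+O((a/|t|)^{1/2})$. Set
\[
\cT g=\int_{-\infty}^t\Phi\,g(t',m)\,dt',\qquad
\cI g=\int_{-\infty}^0\big(g(t',m)-g(t',0)\big)dt'+\int_0^tg(t',m)\,dt' .
\]
The bounds follow by integration, using $0<\ep<\sigma_0$ for $\cT$ and $0<\ep<\frac12$ for $\cI$. For the second part of the norm of $\cI g$, note that $\cI g(t,m)-\cI g(t,0)=\int_{-\infty}^t(g(t',m)-g(t',0))\,dt'$ when $t<0$.
\end{proof}

\begin{lemma}\label{solve}
For some $\ep\in(0,\ep_0)$, the system \eqref{lin} has a bounded linear solution operator
\[
\cS:Z_{\ep-2}\times Y_{\ep-2}\to Z_\ep\times Z_{\ep-1}\times X_{\ep-1}.
\]
If $g=(g_1,g_2)$ vanishes for $t<-T$, then $\cS g|_{t=-T}$ is a $C^\infty$ function of $\xi\in\R^3$, where $|\xi|=m^{1/3}$.
\end{lemma}
\begin{proof}
\emph{Step 1: reduction.} Define $\cK h=(\ell',\pi',f')$ and $h_0=(\ell_0,\pi_0,f_0)$ by
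\begin{align*}
f'&=\cG(\cB h+Kf/\tau),&\pi'&=\cT(c_1f'+\cA h),&\ell'&=\cI(\pi'+f'),\\
f_0&=\cG g_2,&\pi_0&=\cT(c_1f_0+g_1),&\ell_0&=\cI(\pi_0+f_0).
\end{align*}
For every $\ep\in(0,\ep_0)$, $\cK$ is bounded from $B_\ep$ to $Z_\ep\times Z_{\ep-1}\times X_{\ep-1}\subset B_\ep$. A solution of $h=\cK h+h_0$ solves \eqref{lin}. So it suffices to invert $1-\cK$ on some $B_\ep$.

The image under $\cK$ of the unit ball of $B_\ep$ is uniformly equicontinuous on $\{1\le\tau\le4\}$. For $f'$ this is the Sobolev embedding. The functions $\pi'$ and $\ell'$ are uniformly Lipschitz in $t$, so only their dependence on $m$ is in question. Away from the axis, $f'$ and $\cA h$ are Lipschitz in $m$, and the tails of the integrals at $t'=-\infty$ are uniformly small. At the axis $t<0$ we use the norm of $Z_\nu$. At the axis $t>0$, for small $t_1>0$ the times $t'<t_1$ contribute $O((t_1+a)^\ep)$. For $t'\ge t_1$ the integrands converge uniformly as $m\to0$, since $L\to0$.

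\emph{Step 2: choice of the weight.} Identify $h$ with $(\ell,\tau\pi,\tau f)$. Then $\cK$ commutes with dilations. For $1<\Lambda<2$, write $h$ as the sequence $(h_j)$ of its restrictions to $\{\Lambda^j\le\tau<\Lambda^{j+1}\}$, each dilated to $\{1\le\tau<\Lambda\}$. By Step 1,
\[
(\cK h)_i=\sum_j\cK_{i-j}h_j ,
\]
where the $\cK_j$ are compact in the supremum norm and $\|\cK_j\|\le C_\ep\Lambda^{\ep j}$ for every $\ep\in(0,\ep_0)$. The sum represents $\cK$ because its two tails are small in the neighbouring weights. Thus
\[
\hat\cK(z)=\sum_j\cK_jz^{-j}
\]
is an analytic family of compact operators on $1<|z|<\Lambda^{\ep_0}$.

Suppose that $1-\hat\cK(z)$ has a nontrivial kernel at $z=-\Lambda^{\ep_0/2}$. This gives $h=\cK h$, of norm one in $B_{\ep_0/2}$, which is multiplied by $z<-1$ under the dilation by $\Lambda$. Then $\sup|h_1-h_0|\ge2$, where $h_0,h_1$ are now two consecutive terms of its sequence. For $\Lambda$ close to $1$ this contradicts equicontinuity. Fix such a $\Lambda$.

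By the analytic Fredholm theorem \cite{S}, if an analytic family of the form identity minus compact on a connected domain is invertible at one point, then it is invertible outside a discrete set. Choose $\ep$ so that the circle $|z|=\Lambda^\ep$ misses this set. Near the circle $(1-\hat\cK(z))^{-1}=\sum H_jz^{-j}$, with $\sum\|H_j\|\Lambda^{-\ep j}<\infty$. Convolution with $(H_j)$ is the inverse of $1-\cK$ on $B_\ep$.

\emph{Step 3: smoothness.} On $\{t\le-T\}$ use $|\xi|=m^{1/3}$ for all $m$, and give each derivative $\nabla_\xi$ its natural weight $\tau^{-(1+\beta)/3}$. Suppose that $h=\cS g$ has $j$ derivatives which are bounded with these weights; this holds for $j=0$. Then so does $\cB h$. Interior $W^{2,1}_6$ estimates on backward cylinders give $j+1$ bounded derivatives for $f$. The same is true of $\cA h$, because $L/|\xi|^2$ is smooth and $|\xi|^2\av g$ has one more derivative than $g$. Differentiating the formulas for $\cT$ and $\cI$ gives $j+1$ derivatives for $\pi$ and $\ell$. The integrals converge because $\ep<\sigma_0$ and $\ep<(1+\beta)/3$. The assertion follows by induction.
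\end{proof}

\subsection{The nonlinear problem}\label{s43}
\begin{proof}[Proof of Theorems \ref{main2} and \ref{main3}]
We solve \eqref{lag} for $-T\le t<T$ and $0<m<m_*$. Here $m_*=\infty$ for Theorem \ref{main2} and $m_*=6$ for Theorem \ref{main3}. A bar denotes the self-similar solution. All constants are independent of small $T$.

\emph{Step 1: an approximate solution.} Let $\chi(m)$ be a cutoff equal to $1$ for $m\le2$ and to $0$ for $m\ge3$. Choose smooth positive functions $V^0,p^0$ which equal $\bar V(0,m),\bar p(0,m)$ for $m\le4$ and equal $1$ for $m\ge5$. Set
\[
\tilde r=\Big(3\int_0^mV^0\Big)^{1/3}+\chi(m-2)\big(\bar r(t,m)-\bar r(0,m)\big).
\]
For small $|t|$ this defines $\tilde V=\tilde r^2\tilde r_m>0$, $\tilde D$ and $\tilde L$. Let $\tilde p$ solve the second equation of \eqref{lag} with $\tilde p=p^0$ at $t=0$, and put $\tilde F=\tilde D-\tilde p$. The result is the self-similar solution for $m\le4$ and the state $(\rho,u,p)=(1,0,1)$ for $m\ge5$. It satisfies \eqref{lag} except for a bounded error in the third equation, supported in $4\le m\le5$.

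\emph{Step 2: the equation for the correction.} On $m\le6$ we use the norms of $X_\nu,Y_\nu,Z_\nu$ restricted to $|t|<T$. On $m\ge5$ we use the variable $\sigma=m^{1/3}$, take the $W^{2,1}_6$, $L^6$ or supremum norm over unit intervals in $\sigma$, multiply by $\sigma^{11/4}$, and take the supremum. To the norm of $X_\nu$ we add the correspondingly weighted suprema of $f$ and its spatial gradient, so that no embedding constant depends on $T$. Averages remain bounded operators, since $\frac{11}4<3$.

Let $\mathcal E$ be the space of $h\in Z_\ep\times Z_{\ep-1}\times X_{\ep-1}$ with $\ell_t=\pi+f$ and $\pi_t\in Z_{\ep-2}$, with the natural norm. Let $\mathcal E'=Z_{\ep-2}\times Y_{\ep-2}\times\R$. For $(V,p,F)=(\tilde Ve^\ell,\tilde p+\pi,\tilde F+f)$ define
\[
\cN(h)=\Big(p_t-W,\ \ F_t-\Delta_VF+W+\tfrac13(D^2+2L^2),\ \ \int_0^5DV\,dm\Big|_{t=-T}\Big).
\]
In terms of averages taken with $\tilde V$, we have $(r/\tilde r)^3=\av{e^\ell}$ and $3w=\av{De^\ell}/\av{e^\ell}$. Also
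\[
\Delta_VF=\frac r{\tilde r}\,4\tilde rF_m+\Big(\frac r{\tilde r}\Big)^4e^{-\ell}\,\frac{\tilde r^4}{\tilde V}F_{mm}.
\]
Each of the two differential operators on the right maps $X_{\ep-1}$ to $Y_{\ep-2}$, because the Hessian of a radial function controls $f_{\sigma\sigma}$ and $f_\sigma/\sigma$. By \eqref{bg} and the product rule for $Z_\nu$, $\cN$ is a $C^2$ map from a fixed ball of $\mathcal E$ to $\mathcal E'$, with bounded first and second derivatives. By Step 1, $\|\cN(0)\|\le CT^{1/6}$.

\emph{Step 3: an approximate right inverse.} Given $g=(g_1,g_2,g_3)\in\mathcal E'$, we define $\cR g=h^1+h^2+h^3$. Restrict $(g_1,g_2)$ to $\{|t|<T,\ m<3\}$, extend it by zero, and let $h^1$ be $\chi$ times its image under $\cS$. Fix a bump function $\phi\ge0$ supported in $(2,3)$. Let $h^2=c\,((t+T)\phi,\phi,0)$, with $c$ chosen so that the third component of $\cN'(0)(h^1+h^2)$ is $g_3$. Then
\[
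g-\cN'(0)(h^1+h^2)=(g_1',g_2',0)
\]
has norm at most $C\|g\|$. It vanishes for $m\le2$, since an average at $m$ involves only smaller masses.

On $\frac12<m<m_*$ solve $\pi_t=g_1'$ and $f_t-\Delta_{\tilde V}f=g_2'$, with zero data at $t=-T$ and Neumann conditions for $f$. In the variable $\sigma$ the second equation is uniformly parabolic with smooth bounded coefficients. Multiply $f$ by a cutoff which vanishes near $m=\frac12$ and equals $1$ for $m\ge1$, and put $\ell=\int_{-T}^t(\pi+f)$. This defines $h^3$, and $\|h^3\|\le C\|g\|$. The functions $\ell,\pi,f,f_\sigma$ vanish at $t=-T$ and are uniformly H\"older continuous in $t$. So their weighted suprema are $o(1)\|g\|$ as $T\to0$. They control $\cN'(0)h^3-(g_1',g_2',0)$. Hence
\[
\|\cR\|\le C,\qquad\|\cN'(0)\cR-1\|\to0\quad\text{as }T\to0 .
\]
For small $T$ the map $g\mapsto g-\cN(\cR g)$ is therefore a contraction on a ball of radius $CT^{1/6}$. Its fixed point gives $h=\cR g$ with $\cN(h)=0$ and $\|h\|\le CT^{1/6}$. We obtain a solution of \eqref{lag}, and hence of \eqref{rad}.

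\emph{Step 4: the data and the bounds.} By Lemma \ref{solve} and the form of $\cR$, $h|_{t=-T}$ is smooth in $\xi$ and supported in $m\le3$. So $\xi\mapsto x=r\xi/|\xi|$ is a diffeomorphism at $t=-T$, and the data are smooth functions of $x$. For $m\ge5$ they satisfy $\rho=p=1$ and $D=0$. There $u=0$ as well, because the third component of $\cN(h)$ vanishes.

As $h$ is small, $V\asymp\tilde V$, $r\asymp\tilde r$ and $p\asymp\tilde p$. For $m\le4$ we also have $|D|+|w|\le C/\tau$. This gives the positivity of $\rho$ and $p$, and the bounds \eqref{bounds}.

If $m_*=\infty$, then $\rho-1$, $p-1$ and $w$ are $O(|x|^{-11/4})$ at infinity. Together with \eqref{bounds}, this shows that $(\rho-1,u,p-1)$ is bounded in $L^2$. If $m_*=6$, then $r_{tt}=r^2F_m=0$ at $m=6$, and $r_t=0$ there initially. So the gas fills a fixed ball and $u=0$ on its boundary. The scaling $(\rho,u,p)(x,t)\mapsto(l^2\rho,l^{-1}u,p)(lx,t)$ turns this ball into any given one.

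\emph{Step 5: smoothness.} Away from $\Sigma$, $F$ and its spatial gradient are H\"older continuous. Consider first a compact part of $\{-T\le t<0\}$ near the axis, and suppose that $F$ is bounded in $C^{j,c}_\xi$ for some $j\ge1$. The first two equations of \eqref{lag} are an ordinary differential equation for $(\log V,p)$. Its solution is bounded, its data are smooth, and averaging preserves $C^{j,c}$. The usual product estimates and Gronwall's inequality bound $(\log V,p)$ in $C^{j,c}$. By \eqref{chart},
\[
\Delta_V=\mathsf a\Delta_\xi+\mathsf a\,\frac{(\mathsf n-2)\xi}{|\xi|^2}\cdot\nabla_\xi,\qquad
\frac{(\mathsf n-2)\xi}{|\xi|^2}=\int_0^1(\nabla\mathsf n)(l\xi)\,dl .
\]
So the coefficients are in $C^{j-1,c}$, and Schauder estimates give $F\in C^{j+1,c}$.

The same induction applies locally in $m>0$ for all $-T\le t<T$. There $r$ and $w$ are controlled through $r_m=V/r^2$, $(r^3w)_m=DV$, $r_t=rw$ and $w_t=rF_m-w^2$. At $m=6$ the compatibility conditions of all orders hold, since the data are a constant state nearby. The equations then give the time derivatives. So Definition \ref{cav}(i) holds, and a shift of time by $T$ completes the proof.
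\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\nu=1-\gamma(2\beta-1)>0$. By \eqref{bounds}, $p/\rho^\gamma\asymp\tau^{-\nu}$ near the origin for $t\le T$. This gives the first assertion. At $t=T$ the enclosed mass satisfies $m\asymp\tau^{1+\beta}$, so $p/\rho^\gamma\ge c\,m^{-\nu/(1+\beta)}$ for small $m$. By assumption this inequality persists for $t>T$. Hence $\rho^\gamma\le Cp\,m^{\nu/(1+\beta)}$, which proves the second assertion.
\end{proof}

\begin{remark}
The strict inequality $\lambda+\frac23\mu>0$ in \eqref{mul} is used in an essential way. The compression at the centre is isotropic, so only the bulk viscosity heats the central particle. By \eqref{par}, it is $\zeta>0$ which allows $P_0>0$ together with $\gamma(2\beta-1)<1$. The assumption $\kappa=0$ keeps the resulting entropy from diffusing away.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BCG} T. Buckmaster, G. Cao-Labora, J. G\'omez-Serrano, \emph{Smooth imploding solutions for 3D compressible fluids}, arXiv:2208.09445.
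\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi, G. Staffilani, \emph{Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$}, arXiv:2310.05325.
\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller, V. Vicol, \emph{A new class of Euler explosions}, arXiv:2606.18152.
\bibitem{GI} P. Germain, T. Iwabuchi, \emph{Self-similar solutions for compressible Navier--Stokes equations}, arXiv:1903.09958.
\bibitem{GIL} P. Germain, T. Iwabuchi, T. L\'eger, \emph{Backward self-similar solutions for compressible Navier--Stokes equations}, arXiv:1911.00339.
\bibitem{GH} Y. Gu, X. Huang, \emph{Implosion for the three-dimensional full compressible Navier--Stokes equations}, arXiv:2612.07259.
\bibitem{G} G. Guderley, \emph{Starke kugelige und zylindrische Verdichtungsst\"o\ss e in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse}, Luftfahrtforschung 19 (1942), 302--312.
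\bibitem{Ha} P. Hartman, \emph{Ordinary Differential Equations}, Wiley, 1964.
\bibitem{H} D. Hoff, \emph{Spherically symmetric solutions of the Navier--Stokes equations for compressible, isothermal flow with large, discontinuous initial data}, Indiana Univ. Math. J. 41 (1992), 1225--1302.
\bibitem{H2} D. Hoff, \emph{Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data}, J. Differential Equations 120 (1995), 215--254.
\bibitem{HJ} D. Hoff, H. K. Jenssen, \emph{Symmetric nonbarotropic flows with large data and forces}, Arch. Ration. Mech. Anal. 173 (2004), 297--343.
\bibitem{HS} D. Hoff, J. Smoller, \emph{Non-formation of vacuum states for compressible Navier--Stokes equations}, Comm. Math. Phys. 216 (2001), 255--276.
\bibitem{KS} A. V. Kazhikhov, V. V. Shelukhin, \emph{Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas}, J. Appl. Math. Mech. 41 (1977), 273--282.
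\bibitem{K} V. A. Kondrat'ev, \emph{Boundary value problems for elliptic equations in domains with conical or angular points}, Trudy Moskov. Mat. Obshch. 16 (1967), 209--292.
\bibitem{Kr} N. V. Krylov, \emph{Lectures on Elliptic and Parabolic Equations in Sobolev Spaces}, Amer. Math. Soc., 2008.
\bibitem{L} R. B. Lazarus, \emph{Self-similar solutions for converging shocks and collapsing cavities}, SIAM J. Numer. Anal. 18 (1981), 316--371.
\bibitem{Li} J. Li, \emph{Global well-posedness of non-heat conductive compressible Navier--Stokes equations in 1D}, arXiv:1908.00514.
\bibitem{Lb} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski, J. Szeftel, \emph{On the implosion of a compressible fluid I, II}, Ann. of Math. 196 (2022), 567--778, 779--889.
\bibitem{SWWZ} F. Shao, D. Wei, S. Wang, Z. Zhang, \emph{Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases}, arXiv:2501.15701.
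\bibitem{S} S. Steinberg, \emph{Meromorphic families of compact operators}, Arch. Rational Mech. Anal. 31 (1968), 372--379.
\bibitem{X} Z. Xin, \emph{Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density}, Comm. Pure Appl. Math. 51 (1998), 229--240.
\bibitem{XY} Z. Xin, W. Yan, \emph{On blowup of classical solutions to the compressible Navier--Stokes equations}, Comm. Math. Phys. 321 (2013), 529--541.
\bibitem{XYu} Z. Xin, H. Yuan, \emph{Vacuum state for spherically symmetric solutions of the compressible Navier--Stokes equations}, J. Hyperbolic Differ. Equ. 3 (2006), 403--442.
\end{thebibliography}
\end{document}
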